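\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\ini}{\mathrm{in}}
\newcommand{\dd}{\,\mathrm d}

\title{Global well-posedness and asymptotic behavior of the 3D Boltzmann equation under uniform shear of arbitrary strength}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The large time behavior of a sheared Boltzmann gas with hard interactions has been known only for spatially homogeneous solutions in perturbative regimes. We study cutoff hard potentials of exponent $0<\gamma\le1$, including hard spheres, in a three-dimensional Lees--Edwards box. For every shear rate and every density, we prove that each uniform shear flow with finite entropy and six moments is nonlinearly stable under periodic perturbations. The flow need not be close to a Maxwellian. All these solutions obey the law predicted by James, Nota and Vel\'azquez: the temperature grows like $t^{2/\gamma}$ and the velocity profile becomes Maxwellian. The convergence rate is exactly $1/t$, and the spatial variations decay at least like $e^{-ct^2}$. For $\gamma<1$ we also obtain global solutions with arbitrarily large spatial variations, provided that the initial temperature is high enough.
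\end{abstract}

\section{Introduction}

A dilute monatomic gas is described by a density $\mathsf f(t,X,V)\ge0$ of particles with position $X\in\R^3$ and velocity $V\in\R^3$, which solves the Boltzmann equation
\begin{equation}\label{boltz}
\partial_t\mathsf f+V\cdot\nabla_X\mathsf f=Q(\mathsf f,\mathsf f).
\end{equation}
The collision operator acts on the velocity only. It is given by $Q(f,g)=Q^+(f,g)-\nu_gf$, where
\[
Q^+(f,g)(v)=\int_{\R^3}\int_{S^2}B\,f(v')g(v_*')\dd\sigma\dd v_*,\qquad
\nu_g(v)=\int_{\R^3}|v-v_*|^\gamma g(v_*)\dd v_*,
\]
and $v',v_*'=\frac12(v+v_*)\pm\frac12|v-v_*|\sigma$. We consider cutoff hard potentials,
\begin{equation}\label{kernel}
B=|v-v_*|^\gamma\,b\Big(\sigma\cdot\frac{v-v_*}{|v-v_*|}\Big),\qquad 0<\gamma\le1,\qquad 0<b_0\le b\le b_1,\qquad\int_{S^2}b\dd\sigma=1.
\end{equation}
The normalization of $b$ can be absorbed into the density. Hard spheres correspond to $\gamma=1$ and constant $b$. The Chapman--Enskog viscosity of this gas at temperature $\theta$ is $\mu_0\theta^\alpha$ with $\alpha=1-\gamma/2$.

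Without shear, unique global solutions are known in several regimes. In 1974, Ukai \cite{Uk} treated data near a Maxwellian on the torus. In 1984, Illner and Shinbrot \cite{IS} treated data near vacuum in the whole space. In 1987, Arkeryd, Esposito and Pulvirenti \cite{AEP} considered weakly inhomogeneous data; see also Gualdani, Mischler and Mouhot \cite{GMM}. In 2017, Duan, Huang, Wang and Yang \cite{DHWY} allowed large amplitudes when the relative entropy is small. For general data one has the renormalized solutions of DiPerna and Lions \cite{DiL}.

The basic nonequilibrium state of a gas is the \emph{uniform shear flow}
\[
\mathsf f=F(t,V-aAX),\qquad Av=(v_2,0,0),
\]
where $a\ge0$ is the shear rate. It goes back to Truesdell \cite{Tr} and Galkin \cite{Ga}; see \cite{GS} for the physical theory and Cercignani \cite{Ce} for existence. For Maxwell molecules ($\gamma=0$) and small $a$, non-Maxwellian self-similar profiles were constructed and studied by James, Nota and Vel\'azquez \cite{JNV1}, by Bobylev, Nota and Vel\'azquez \cite{BNV}, and by Duan and Liu \cite{DL1}. In 2025, Duan, Liu and Shen \cite{DLS} constructed global spatially inhomogeneous perturbations on the torus in that setting. Related flows for the Landau equation are studied in \cite{CGN}.

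Hard potentials behave differently, because the collision frequency grows with the temperature. In 2019, James, Nota and Vel\'azquez \cite{JNV2} predicted by a formal Hilbert expansion that $F$ approaches a Maxwellian whose temperature grows like $t^{2/\gamma}$. Kepka \cite{Ke} proved this for data close to a Maxwellian of high temperature. Duan and Liu \cite{DL2} proved it for small $a$ and data close to a Maxwellian. Both results concern spatially homogeneous solutions. To our knowledge two questions have remained open. Does every uniform shear flow follow the predicted law? Are these flows stable as solutions of \eqref{boltz}?

We answer both questions affirmatively. Our starting point is an idea from fluid dynamics. In 2025, Li, Lu and Shang \cite{LLS} obtained large global solutions of the compressible Navier--Stokes equations with viscosity $\theta^\alpha$, for a range of exponents $\alpha\ge2$, by taking the background temperature $\bar\theta$ as the only large parameter. In the time variable $\tau=\bar\theta^{1-\alpha}t$, their density perturbation is damped at a fixed rate and is driven by sources that are small at high temperature. The comparison constants are fixed first and the temperature is chosen last. For the gas \eqref{kernel} we have $\bar\theta^{1-\alpha}=\bar\theta^{\gamma/2}$, so this time variable counts collisions. We prove a high-temperature criterion of a similar form. We then show that the shear itself brings the gas into the regime where the criterion applies.

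We impose the periodic conditions of Lees and Edwards \cite{LE} by writing
\[
\mathsf f(t,X,V)=f\big(t,(I-atA)X,V-aAX\big),
\]
with $f(t,x,v)$ defined for $x\in\T^3=\R^3/2\pi\Z^3$. Since $A^2=0$, equation \eqref{boltz} becomes
\begin{equation}\label{main}
\partial_tf+\big((I-atA)v\big)\cdot\nabla_xf-av_2\partial_{v_1}f=Q(f,f),\qquad f|_{t=0}=f_{\ini}.
\end{equation}
Uniform shear flows are the solutions that do not depend on $x$. Write $f=\sum_{q\in\Z^3}f_q(t,v)e^{iq\cdot x}$, let $\bar f$ be the mode $q=0$, and put $f_{\ne}=f-\bar f$. With $\br v=(1+|v|^2)^{1/2}$, let $X_m$ be the space with norm
\[
\|f\|_m=\sum_{q\in\Z^3}\int_{\R^3}|f_q(v)|\br v^m\dd v .
\]
Its $x$-independent elements form the weighted space $L^1_m$. A \emph{solution} is a real function, continuous in time with values in $X_4$, which satisfies \eqref{main} integrated along characteristics. We call $f_{\ini}\in X_4$ \emph{admissible} if
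\[
f_{\ini}\ge0,\qquad\int\bar f_{\ini}\dd v=\bar\rho>0,\qquad\int v\bar f_{\ini}\dd v=0 .
\]
The last condition can always be arranged by a change of frame. We define the temperature and the normalized profile of $f$ by
\[
\theta(t)=\frac1{3\bar\rho}\int|v|^2\bar f\dd v,\qquad G[f](t,x,v)=\bar\rho^{-1}\theta^{3/2}f(t,x,\sqrt\theta\,v),
\]
and we put $M(v)=(2\pi)^{-3/2}e^{-|v|^2/2}$. Our first result is the following.

\begin{theorem}[Stability of uniform shear flow]\label{th1}
Assume \eqref{kernel}, and let $a\ge0$ and $\bar\rho>0$ be arbitrary. Let $F_{\ini}\in L^1_6$ be admissible with $F_{\ini}\log F_{\ini}\in L^1$, and let $F$ be the uniform shear flow with this datum. For every $\varepsilon>0$ there is $\eta>0$ with the following property. If $f_{\ini}$ is admissible with the same $\bar\rho$ and
\[
\|f_{\ini}-F_{\ini}\|_4\le\eta,
\]
then \eqref{main} has a unique global solution $f$. It is nonnegative, and
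\[
\sup_{t\ge0}\|G[f](t)-G[F](t)\|_4\le\varepsilon .
\]
\end{theorem}

\begin{remark}
The shear rate, the mean free path, the initial temperature and the distance from $F_{\ini}$ to the Maxwellians are all unrestricted. The radius $\eta$ depends on them, and we do not estimate it. The case $a=0$ is essentially contained in \cite{AEP,GMM}; the new case is $a>0$.
\end{remark}

At high temperature the spatial variations need not be small.

\begin{theorem}[Global large solutions at high temperature]\label{th2}
Assume \eqref{kernel}. Let $g_{\ini}(x,v)\ge0$ satisfy
\[
\int(1,v,|v|^2)\,\bar g_{\ini}\dd v=(1,0,3),\qquad \bar g_{\ini}\log\bar g_{\ini}\in L^1,\qquad
\sum_q\int|g_{\ini,q}|e^{\lambda_0|v|^2}\dd v<\infty
\]
for some $\lambda_0>0$. There is $\varepsilon_0=\varepsilon_0(g_{\ini},\gamma,b)>0$ such that, if
\begin{equation}\label{thresh}
\bar\rho\,\bar\theta^{-(1-\gamma)/2}+a\,\bar\rho^{-1}\bar\theta^{-\gamma/2}\le\varepsilon_0,
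\end{equation}
then \eqref{main} with $f_{\ini}=\bar\rho\,\bar\theta^{-3/2}g_{\ini}(x,v/\sqrt{\bar\theta})$ has a unique global solution, and it is nonnegative.
\end{theorem}

\begin{remark}
If $\gamma<1$, condition \eqref{thresh} holds for any fixed $a$ and $\bar\rho$ once $\bar\theta$ is large. For hard spheres the mean free path does not depend on the temperature, and $\bar\rho$ must be small as well. The initial density may vanish on open sets, and the relative entropy may be arbitrarily large. Even for $a=0$, such data are not covered by \cite{AEP,GMM,DHWY}.
\end{remark}

We turn to the large time behavior. Let $\cL h=Q(h,M)+Q(M,h)$, and let $\Pi$ be the orthogonal projection of $L^2(M^{-1}\dd v)$ onto the span of $M$, $v_iM$ and $|v|^2M$. The Chapman--Enskog corrector $\chi\in L^2(M^{-1}\dd v)$ and the viscosity constant are defined by
\begin{equation}\label{chi}
\cL\chi=-v_1v_2M,\qquad\Pi\chi=0,\qquad\mu_0=\int v_1v_2\chi\dd v>0 .
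\end{equation}

\begin{theorem}[Asymptotic behavior]\label{th3}
Let $f$ be a solution obtained in Theorem \ref{th1} or Theorem \ref{th2}. In particular, $f$ may be any of the flows $F$ of Theorem \ref{th1}. If $a>0$, then as $t\to\infty$,
\begin{align}
\theta(t)^{\gamma/2}&=\frac{\gamma\mu_0a^2}{3\bar\rho}\,t+O(\log t),\label{as1}\\
\Big\|G[f](t)-M+\frac{a}{\bar\rho\,\theta(t)^{\gamma/2}}\,\chi\Big\|_4&=O(t^{-2}),\label{as2}\\
\|f_{\ne}(t)\|_4&=O(e^{-ct^2})\quad\text{for some }c>0.\label{as3}
\end{align}
If $a=0$, then $\theta$ is constant and $\|G[f](t)-M\|_4=O(e^{-ct})$.
\end{theorem}

\begin{remark}
For $a>0$, \eqref{as1} and \eqref{as2} give $t\|G[f]-M\|_4\to3\|\chi\|_4/(\gamma\mu_0a)$, so the rate $1/t$ is exact. They also give Newton's law for the shear stress,
\[
\int v_1v_2\bar f\dd v=-\mu_0\theta^{1-\gamma/2}a\,\big(1+O(t^{-1})\big).
\]
Thus the law of \cite{JNV2} for simple shear holds without the closeness and smallness assumptions of \cite{Ke,DL2}, and it persists under spatial perturbations. We do not treat non-cutoff kernels, or the other homoenergetic flows considered in \cite{JNV2,Ke}.
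\end{remark}

Let us describe the proofs. They are governed by the shear per collision time and by the Knudsen number,
\begin{equation}\label{numbers}
\delta(t)=\frac{a}{\bar\rho\,\theta(t)^{\gamma/2}},\qquad\kappa(t)=\frac{\theta(t)^{(1-\gamma)/2}}{\bar\rho}.
\end{equation}

\begin{itemize}
\item \emph{The high-temperature criterion.}
We bound the deviation from $M-\delta\chi$ by a transient $e^{-c\tau}$ and a source $\delta^2$. We first fix a time interval in the variable $\tau$, and then take $\delta$ small. The shear term contains a velocity derivative and is not a bounded perturbation of $\cL$. We split off a finite-rank part of $\cL$, a variant of the decompositions in \cite{Mo,GMM}. The shear then has to be treated perturbatively only on finitely many smooth functions. The use of absolutely summable Fourier series follows \cite{DLSS,DLS}.

\item \emph{Heating by the shear.}
This step removes the temperature threshold. The entropy produced during $\tau$ collision times is only $O(\log\tau)$. On the other hand, the stress equation shows that a shear of size $\delta$ cannot be sustained without producing entropy. Hence there are times at which both $\delta$ and the entropy production are small. At such times $G[F]$ is strongly close to $M$. The proof of this last fact uses the smoothing of the iterated gain term, an effect exploited by Abrahamsson \cite{Ab}.

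\item \emph{Large spatial variations.}
When $\kappa$ is large, the nonzero modes oscillate rapidly in $v$ and drop out of the collision integrals. They are then damped by the loss term alone, while the spatial mean follows the homogeneous equation. After a fixed number of collision times the criterion applies.
\end{itemize}

Section \ref{s2} collects the notation and the preliminary lemmas. Section \ref{s3} contains the criterion, the heating argument, and the proofs of Theorems \ref{th1} and \ref{th2}. Theorem \ref{th3} is proved in Section \ref{s4}.

\section{Preliminaries}\label{s2}

For a weight $\omega(v)\ge1$ we put $\|f\|_\omega=\sum_q\int|f_q|\omega\dd v$. A function $G(v)\ge0$ is \emph{normalized} if $\int(1,v,|v|^2)G\dd v=(1,0,3)$. We write $G_*=G(v_*)$, $G'=G(v')$ and $G_*'=G(v_*')$. The constants $C$ and $c$ may depend on $\gamma$, on $b$, and on the quantities fixed in each statement.

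We use the weak form
\begin{equation}\label{weak}
\int\big[Q^+(f,g)+Q^+(g,f)\big]\phi\dd v=\iiint Bf g_*\big(\phi(v')+\phi(v_*')\big)\dd\sigma\dd v_*\dd v .
\end{equation}
If $\omega=\br v^m$ or $\omega=e^{\lambda\br v^2}$, then $\omega(v')\le\omega(v)\omega(v_*)$. Together with $|v-v_*|^\gamma\le\br v^\gamma+\br{v_*}^\gamma$ and convolution in $q$, this gives
\begin{equation}\label{bil}
\|Q(f,g)\|_\omega\le C\big(\|\br v^\gamma f\|_\omega\|g\|_\omega+\|f\|_\omega\|\br v^\gamma g\|_\omega\big).
\end{equation}
Solutions with admissible data keep their mass and their zero momentum. Testing \eqref{main} with $|v|^2$ gives
\begin{equation}\label{temp}
\theta'(t)=-\tfrac23a\theta P,\qquad P(t):=\int v_1v_2\,\overline{G[f]}\dd v .
\end{equation}
For nonnegative solutions $|P|\le\frac32$. In the time variable $\tau$ defined by $\dd\tau=\bar\rho\,\theta^{\gamma/2}\dd t$, and for $a>0$, \eqref{temp} reads
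\begin{equation}\label{y}
\frac{\dd}{\dd\tau}\frac1\delta=-\frac\gamma3P .
\end{equation}

We also rescale with a frozen temperature. Given $t_0\ge0$ and $\Theta>0$, put
\begin{equation}\label{scale}
f(t,x,v)=\bar\rho\,\Theta^{-3/2}g(\tau,x,v/\sqrt\Theta),\qquad\tau=\bar\rho\,\Theta^{\gamma/2}(t-t_0).
\end{equation}
Let $\delta$ and $\kappa$ be the numbers \eqref{numbers} at temperature $\Theta$. Then \eqref{main} becomes $(\partial_\tau+\cT)g=Q(g,g)$, where $\cT$ acts on the mode $q$ as
\[
\cT_\xi=i(\xi\cdot v-\delta\tau\xi_1v_2)-\delta v_2\partial_{v_1},\qquad\xi=\kappa\,(q_1,\,q_2-at_0q_1,\,q_3).
\]
Considering separately $q_1\neq0$ and $q_1=0$, we see that
\begin{equation}\label{freq}
|\xi|\ge\kappa\qquad\text{for all }q\ne0\text{ and all }t_0 .
\end{equation}
The free flow $U(\tau)$ of $\partial_\tau+\cT$ acts on this mode by
\begin{equation}\label{free}
U_\xi(\tau)h(v)=e^{-i\tau\xi\cdot v}h(v+\delta\tau Av).
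\end{equation}
Equation \eqref{main} itself has this form, with $\kappa=1$, $\delta=a$ and $t_0=0$.

The first lemma contains a Povzner inequality in the form due to Bobylev \cite{Bo}.

\begin{lemma}\label{Lk}
There is $\varpi\in(0,1)$ such that the following statements hold for $m\ge4$.

\emph{(i)} $\int_{S^2}b\,(\br{v'}^m+\br{v_*'}^m)\dd\sigma\le\varpi_0(\br v^2+\br{v_*}^2)^{m/2}$, where $\varpi_0=1-\frac{4\pi}3b_0<\varpi$.

\emph{(ii)} Let $0\le F\in L^1_{m+1}$, and write $Q(h,F)+Q(F,h)=-\nu_Fh+K_Fh$. Then $K_Fh=\int h(w)k^F_w\dd w$, where $w\mapsto k_w^F$ is continuous with values in $L^1_m$, and
\[
\|k_w^F\|_m\le\varpi\,\nu_F(w)\br w^m+C\|F\|_{m+1}\br w .
\]

\emph{(iii)} If $G$ is normalized, then $\nu_G(v)\ge c\br v^\gamma$, where $c>0$ depends only on an upper bound for $\|G\|_4$.
\end{lemma}

\begin{proof}
(i) Put $E=\br v^2+\br{v_*}^2$. Then $\br{v'}^2=E(1+s)/2$ and $\br{v_*'}^2=E(1-s)/2$, where $|s|\le|n\cdot\sigma|$ for a unit vector $n$ parallel to $v+v_*$. Hence $\br{v'}^m+\br{v_*'}^m\le E^{m/2}(1+(n\cdot\sigma)^2)/2$. Now integrate and use $b\ge b_0$.

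(ii) By \eqref{weak}, $k_w^F+|\cdot-w|^\gamma F$ is the sum of the images of the measure $BF_*\dd\sigma\dd v_*$, with $v=w$, under the maps $v'$ and $v_*'$. For fixed $\sigma$ these maps have Jacobians $\frac18\big(1\pm\sigma\cdot\frac{v_*-w}{|v_*-w|}\big)$, which are nonzero almost everywhere. So $k_w^F$ is a function. The bound follows from (i), because $\varpi_0E^{m/2}\le\varpi\br w^m+C\br{v_*}^m$ with $\varpi=(1+\varpi_0)/2$. Finally, $k_w^F$ is the translate by $w$ of $k_0^{F(\cdot+w)}$, and $F\mapsto k_0^F$ is a bounded linear map from $L^1_{m+1}$ to $L^1_m$. This gives the continuity.

(iii) Write $2=s\gamma+4(1-s)$. H\"older's inequality gives
\[
|v|^2+3=\int|v-v_*|^2G_*\dd v_*\le\nu_G(v)^s\big(C\|G\|_4\br v^4\big)^{1-s}.\qedhere
\]
\end{proof}

The next lemma is Di Blasio's estimate \cite{DB}, applied at each point $x$.

\begin{lemma}\label{Lu}
A solution with nonnegative datum is nonnegative, and it is the only solution with that datum.
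\end{lemma}

\begin{proof}
Write $f=f_+-f_-$. We have
\[
-\mathbf 1_{\{f<0\}}Q(f,f)\le Q^+(f_+,f_-)+Q^+(f_-,f_+)-\nu_{f_+}f_-+\nu_{f_-}f_- .
\]
By \eqref{weak} and the conservation of energy in collisions, the integral of the right-hand side against $\br v^2\dd v$ equals $\int\nu_{f_-}|f|\br v^2\dd v$. This is at most $C\|f\|_4\int f_-\br v^2\dd v$ at every $x$. The characteristic flow preserves the Lebesgue measure, so
\[
\frac{\dd}{\dd t}\iint f_-\br v^2\dd v\dd x\le C(a+\|f\|_4)\iint f_-\br v^2\dd v\dd x .
\]
Hence $f_-=0$. For two nonnegative solutions put $g=f_1-f_2$ and $s=f_1+f_2$. Then $Q(f_1,f_1)-Q(f_2,f_2)=\frac12(Q(g,s)+Q(s,g))$, and the same computation gives
\begin{equation}\label{diblasio}
\int\operatorname{sgn}(g)\big(Q(f_1,f_1)-Q(f_2,f_2)\big)\br v^2\dd v\le\int\nu_{|g|}s\br v^2\dd v\le C\|s\|_4\int|g|\br v^2\dd v .
\end{equation}
Gronwall's inequality yields $g=0$.
\end{proof}

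The entropy and its production are
\[
H(F)=\int F\log F\dd v,\qquad D(F)=\frac14\iiint B\,(F'F_*'-FF_*)\log\frac{F'F_*'}{FF_*}\dd\sigma\dd v_*\dd v .
\]
The following existence result is standard \cite{Ar,Ce}. We recall its proof to obtain the exact statement that we need.

\begin{proposition}\label{Phom}
Let $F_{\ini}$ be as in Theorem \ref{th1}. Then \eqref{main} has a global $x$-independent solution $F\in C([0,\infty);L^1_5)$. It is locally bounded in time with values in $L^1_6$, and
\begin{equation}\label{Hthm}
H(F(t))+\int_0^tD(F)\dd s\le H(F_{\ini}).
\end{equation}
\end{proposition}

\begin{proof}
Replace $|v-v_*|$ by $\min\{|v-v_*|,n\}$ in the kernel. The resulting operator $Q_n$ is bounded on $L^1_6$. In the variable $(I+atA)v$, the truncated equation is therefore an ordinary differential equation in $L^1_6$. Its solution $F_n$ is nonnegative by the proof of Lemma \ref{Lu}. By Lemma \ref{Lk}(i) and interpolation of moments,
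\[
\frac{\dd}{\dd t}\|F_n\|_2\le a\|F_n\|_2,\qquad\frac{\dd}{\dd t}\|F_n\|_6\le C(a+\|F_n\|_2)\|F_n\|_6 .
\]
So $F_n$ is global and is bounded in $L^1_6$ on bounded intervals, uniformly in $n$.

Next, $F_n$ satisfies \eqref{Hthm} with the truncated kernel. To see this, replace the shear by the maps $F\mapsto F(v+ahAv)$, applied at the times $h,2h,\dots$. These maps preserve $H$, so the inequality follows from the classical $H$-theorem \cite{Ar,CIP}. As $h\to0$ the solutions converge in $L^1_6$, by Gronwall's inequality and the strong continuity of the shear. Both $H$ and $D$ are lower semicontinuous under this convergence.

For $n'>n$ we have $\|(Q_{n'}-Q_n)(F_n,F_n)\|_2\le Cn^{-1}\|F_n\|_4^2$. By \eqref{diblasio}, which also holds for $Q_{n'}$, the sequence $F_n$ is Cauchy in $C([0,T];L^1_2)$. By interpolation it is Cauchy in $C([0,T];L^1_5)$. Its limit has the stated properties.
\end{proof}

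All our inhomogeneous solutions are produced by the following lemma.

\begin{lemma}\label{Lp}
Let $T>0$, let $\omega(\tau,v)\ge1$ be smooth, and let $\nu_1(\tau,v)\ge0$ and $d(\tau,v)\ge0$ be locally bounded. Let $\mathcal K(\tau)$ be linear operators. Assume that on $[0,T]$, for some $\varpi\in(0,1)$ and $C_0>0$,
\begin{gather*}
(\partial_\tau-\delta v_2\partial_{v_1})\log\omega\le\nu_1-d+C_0,\qquad
\|\mathcal Kh\|_\omega\le\varpi\|dh\|_\omega+C_0\|h\|_\omega,\\
\|Q(g,h)\|_\omega\le C_0\big(\|dg\|_\omega\|h\|_\omega+\|g\|_\omega\|dh\|_\omega\big).
\end{gather*}
Put $[h]=\sup_{[0,T]}\|h\|_\omega+\int_0^T\|dh\|_\omega\dd\tau$ and $\epsilon=\|h_{\ini}\|_\omega+\int_0^T\|r\|_\omega\dd\tau$. Then the problem
\[
(\partial_\tau+\cT+\nu_1)h=\mathcal Kh+r,\qquad h(0)=h_{\ini},
\]
has a unique solution with $[h]<\infty$, and $[h]\le C\epsilon$. If $\epsilon\le\epsilon_1$, a solution with $[h]\le C\epsilon$ also exists when $Q(h,h)$ is added to the right-hand side. The constants $C$ and $\epsilon_1>0$ depend only on $T$, $\varpi$ and $C_0$.
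\end{lemma}

\begin{proof}
Solve $(\partial_\tau+\cT+\nu_1)h=R$ along characteristics. The first assumption gives, in integrated form,
\begin{equation}\label{energy}
\frac{\dd}{\dd\tau}\|h\|_\omega+\|dh\|_\omega\le C_0\|h\|_\omega+\|R\|_\omega .
\end{equation}
Multiply by $e^{-\Lambda\tau}$ with $\Lambda=C_0+C_0/\varpi$. By the second assumption, the map that sends $\tilde h$ to the solution with $R=\mathcal K\tilde h+r$ is a contraction, with factor $\varpi$, for the norm
\[
\int_0^Te^{-\Lambda\tau}\big(\|dh\|_\omega+C_0\varpi^{-1}\|h\|_\omega\big)\dd\tau .
\]
This solves the linear problem, and \eqref{energy} then bounds the supremum. Since $\int_0^T\|Q(g,h)\|_\omega\dd\tau\le2C_0[g][h]$, a second contraction argument solves the nonlinear problem.
\end{proof}

By \eqref{bil} and Lemma \ref{Lk}, this lemma applies with
\begin{equation}\label{choice}
\omega=\br v^4,\qquad\nu_1=d=\nu_F,\qquad\mathcal K=K_F,
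\end{equation}
where $F$ is either $M$ or a flow from Proposition \ref{Phom}. In this case the explicit formula along characteristics shows that the solutions are continuous in time with values in $X_4$.

We write $\nu=\nu_M$, $K=K_M$ and $k_w=k_w^M$, so that $\cL=-\nu+K$. We shall use two known results.

\begin{lemma}[\cite{Uk,Ka}; see also {\cite[Chapter 3]{Gl}}]\label{Lspec}
The operator $\cL$ is self-adjoint and nonpositive on $L^2(M^{-1}\dd v)$. Its kernel is the range of $\Pi$. In operator norm, for all $\tau\ge0$ and $\xi\in\R^3$,
\[
\|e^{\tau\cL}(I-\Pi)\|\le e^{-c\tau},\qquad\|e^{\tau(\cL-i\xi\cdot v)}\|\le C\exp\Big(-\frac{c\,\tau|\xi|^2}{1+|\xi|^2}\Big).
\]
\end{lemma}

\begin{lemma}[\cite{Bo,ACGM}]\label{Lgauss}
Let $F$ be an energy-conserving solution of $\partial_tF=Q(F,F)$ such that $\int F(0)e^{\lambda_0|v|^2}\dd v<\infty$ for some $\lambda_0>0$. Then $\sup_{t\ge0}\int F(t)e^{\lambda|v|^2}\dd v<\infty$ for some $\lambda>0$.
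\end{lemma}

The space $L^2(M^{-1}\dd v)$ embeds in every $L^1_m$, and $\Pi$ extends to $L^1_2$. Lemma \ref{Lspec} shows that \eqref{chi} determines $\chi$ and that $\mu_0=-\int\chi\,\cL\chi\,M^{-1}\dd v>0$.

\begin{lemma}\label{Lsplit}
For each $m\ge4$ there are finitely many $\phi_j,\psi_j\in C_c^\infty(\R^3)$ such that
\begin{equation}\label{split}
Kh=\sum_j\psi_j\int\phi_jh\dd v+\mathcal Rh,\qquad\|\mathcal Rh\|_m\le\frac{1+\varpi}2\|\nu h\|_m .
\end{equation}
Moreover, $\nabla\chi\in L^1_5$.
\end{lemma}

\begin{proof}
By Lemma \ref{Lk}, $\|k_w\|_m\le\frac{1+3\varpi}4\nu(w)\br w^m$ outside some ball. Let $\zeta\in C_c^\infty$ take values in $[0,1]$ and equal $1$ on this ball. The map $w\mapsto k_w$ is uniformly continuous on the support of $\zeta$. A partition of unity and the density of $C_c^\infty$ in $L^1_m$ therefore give $\phi_j,\psi_j$ with
\[
\Big\|\zeta(w)k_w-\sum_j\phi_j(w)\psi_j\Big\|_m\le\frac{1-\varpi}4\inf\nu\qquad\text{for all }w .
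\]
This proves \eqref{split}. With $m=5$ it implies, for $u\in L^1_6$,
\begin{equation}\label{res}
\|u\|_5\le C\|\cL u\|_5+C\sum_j\Big|\int\phi_ju\dd v\Big| .
\end{equation}
Let $T_s$ be the translation by $s$ in a coordinate direction, and put $u_s=(T_s\chi-\chi)/s$. Since $Q$ commutes with translations,
\[
\cL u_s=-\frac{T_s(v_1v_2M)-v_1v_2M}s-Q\Big(T_s\chi,\frac{T_sM-M}s\Big)-Q\Big(\frac{T_sM-M}s,T_s\chi\Big).
\]
This converges in $L^1_5$ as $s\to0$. The numbers $\int\phi_ju_s\dd v$ converge because $\phi_j$ is smooth. By \eqref{res}, $u_s$ is Cauchy in $L^1_5$.
\end{proof}

\section{Global Existence of Solutions}\label{s3}

For a solution $f$ we write $G=G[f]$ and
\[
\cE(t)=\|G(t)-M+\delta(t)\chi\|_4,\qquad\cN(t)=\|G_{\ne}(t)\|_4 .
\]
Theorems \ref{th1} and \ref{th2} rest on the following two propositions.

\begin{proposition}[High-temperature criterion]\label{P1}
For each $\kappa_0>0$ there are positive constants $\eta_0,c,C$, depending only on $\kappa_0$, $\gamma$ and $b$, with the following property. Suppose that $f(t_0)$ is admissible and
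\[
\kappa(t_0)\ge\kappa_0,\qquad\eta:=\|G(t_0)-M\|_4+\delta(t_0)\le\eta_0 .
\]
Then the solution exists on $[t_0,\infty)$. With $\tau(t)=\int_{t_0}^t\bar\rho\,\theta^{\gamma/2}\dd s$, it satisfies
\begin{equation}\label{crit}
\delta(t)\le2\delta(t_0),\qquad\cE(t)\le C\eta e^{-c\tau(t)}+C\delta(t)^2,\qquad\cN(t)\le C\eta e^{-c\tau(t)} .
\end{equation}
In particular, $\|G(t)-M\|_4\le C\eta$ for all $t\ge t_0$.
\end{proposition}

\begin{proposition}[Heating by the shear]\label{P2}
Let $F$ be a flow from Proposition \ref{Phom}, with any $a\ge0$. Then $\inf_t\theta(t)>0$ and $\sup_t\|G[F](t)\|_5<\infty$. Moreover, there are times $t_n\to\infty$ such that
\[
\|G[F](t_n)-M\|_4+\delta(t_n)\to0 .
\]
\end{proposition}

\subsection{Proof of Proposition \ref{P1}}

\subsubsection{Linear estimates on one time interval}

\begin{lemma}\label{Llin}
For each $\kappa_1>0$ there are $\tau_*\ge1$ and $\delta_*>0$ with the following property. Let $0\le\delta\le\delta_*$, and let $h(\tau,v)$ solve $(\partial_\tau+\cT_\xi)h=\cL h$ with $h(0)\in L^1_4$. Assume either that $|\xi|\ge\kappa_1$, or that $\xi=0$ and $\Pi h(0)=0$. Then
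\[
\|h(\tau_*)\|_4\le\tfrac18\|h(0)\|_4 .
\]
\end{lemma}

\begin{proof}
Write $h(\tau)=S_\xi(\tau)h(0)$. By Lemma \ref{Lp} and \eqref{choice}, these operators are bounded on bounded time intervals, uniformly in $\xi$ and in $\delta\le1$. The solution operator from time $s$ to time $\tau$ is $S_{\xi(s)}(\tau-s)$, where $\xi(s)=(\xi_1,\xi_2-\delta s\xi_1,\xi_3)$. Fix the splitting \eqref{split} with $m=4$.

\textbf{Step 1}: Evolution of the functions $\psi_j$.

Let $\delta_n\to0$. Suppose either that all $\xi_n=0$, or that all $|\xi_n|\ge\kappa_1/2$. Put $\Pi_*=\Pi$ in the first case and $\Pi_*=0$ in the second. We claim that for every $r\ge0$,
\begin{equation}\label{claim}
\limsup_{n\to\infty}\|(I-\Pi_*)S_{\xi_n}(r)\psi_j\|_4\le Ce^{-cr},
\end{equation}
where $C$ and $c$ depend only on $\kappa_1$. Let $U_n$ be the flow \eqref{free} with parameters $\xi_n,\delta_n$. Passing to a subsequence, we may assume that $\xi_n$ converges or tends to infinity.

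Suppose that $\xi_n\to\xi$. The function $u(r)=e^{r(\cL-i\xi\cdot v)}\psi_j$ is continuous with values in every $L^1_m$. The operators $V_n(r)=U_n(r)e^{ir\xi\cdot v}$ are bounded on $L^1_m$, uniformly for bounded $r$, and converge strongly to the identity. We have
\[
(\partial_r+\cT_{\xi_n}-\cL)V_nu=V_n\cL u-\cL V_nu,
\]
and the right-hand side tends to $0$ in $L^1_4$, pointwise and boundedly in $r$. By Lemma \ref{Lp}, $S_{\xi_n}(r)\psi_j\to u(r)$ in $L^1_4$. So \eqref{claim} follows from Lemma \ref{Lspec}.

Suppose that $|\xi_n|\to\infty$. Put $u_n(r)=U_n(r)(e^{-r\nu}\psi_j)$. Then
\[
(\partial_r+\cT_{\xi_n}-\cL)u_n=\big[\nu u_n-U_n(\nu e^{-r\nu}\psi_j)\big]-Ku_n .
\]
The bracket tends to $0$ in $L^1_4$ because $\delta_n\to0$. For the same reason,
\[
Ku_n(r)=\int e^{-ir\xi_n\cdot w}e^{-r\nu(w)}\psi_j(w)k_w\dd w+o(1)\qquad\text{in }L^1_4 .
\]
For $r>0$ this tends to $0$, by the Riemann--Lebesgue lemma for $L^1_4$-valued functions. Both terms are bounded for bounded $r$. Lemma \ref{Lp} gives $S_{\xi_n}(r)\psi_j-u_n(r)\to0$. Now \eqref{claim} follows from $\inf\nu>0$.

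\textbf{Step 2}: General data.

Let $\tilde h$ solve $(\partial_\tau+\cT_\xi+\nu)\tilde h=\mathcal R\tilde h$ with $\tilde h(0)=h(0)$. By \eqref{energy} and \eqref{split},
\[
\frac{\dd}{\dd\tau}\|\tilde h\|_4+\frac{1-\varpi}2\|\nu\tilde h\|_4\le2\delta\|\tilde h\|_4 .
\]
So $\|\tilde h(\tau)\|_4\le e^{-c\tau}\|h(0)\|_4$ for small $\delta$, uniformly in $\xi$. Duhamel's formula gives
\[
h(\tau)=\tilde h(\tau)+\sum_j\int_0^\tau\Big(\int\phi_j\tilde h(s)\dd v\Big)S_{\xi(s)}(\tau-s)\psi_j\dd s .
\]
Consider sequences $\delta_n\to0$, $\xi_n$ and $h_n$ that fall under one of the two cases of the lemma, with $\|h_n(0)\|_4=1$. Fix $\tau$. For large $n$ we have $|\xi_n(s)|\ge|\xi_n|/2$ on $[0,\tau]$. By \eqref{claim} and Fatou's lemma,
\[
\limsup_{n\to\infty}\|(I-\Pi_*)h_n(\tau)\|_4\le C(1+\tau)e^{-c\tau},
\]
with constants independent of $\tau$ and of the sequences. If $\xi_n=0$, testing the equation with $1$, $v$ and $|v|^2$ gives $\|\Pi h_n(\tau)\|_4\le C\delta_n\int_0^\tau\|h_n\|_4\dd s\to0$.

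Fix $\tau_*\ge1$ with $C(1+\tau_*)e^{-c\tau_*}\le\frac1{16}$. If no $\delta_*$ had the required property, there would be such sequences with $\|h_n(\tau_*)\|_4>\frac18$. This is a contradiction.
\end{proof}

\subsubsection{Nonlinear estimates on one time interval}

Put $\kappa_1=2^{-(1-\gamma)/\gamma}\kappa_0$, and take $\tau_*$ from Lemma \ref{Llin}. A subscript $j$ denotes the value at time $t_j$, and we define
\[
t_{j+1}=t_j+\frac{\tau_*}{\bar\rho\,\theta_j^{\gamma/2}} .
\]

\begin{lemma}\label{Lstep}
There are $\eta_1>0$ and $C_1$, depending only on $\kappa_1$, $\gamma$ and $b$, with the following property. Suppose that $f(t_j)$ is admissible, $\kappa(t_j)\ge\kappa_1$ and $\cE_j+\delta_j\le\eta_1$. Then the solution exists on $[t_j,t_{j+1}]$. On this interval,
\begin{equation}\label{step1}
\cE\le C_1(\cE_j+\delta_j^2),\qquad\cN\le C_1\cN_j,\qquad|\theta/\theta_j-1|\le C_1\delta_j(\cE_j+\delta_j).
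\end{equation}
At its endpoint,
\begin{equation}\label{step2}
\cE_{j+1}\le\tfrac12\cE_j+C_1\delta_j^2,\qquad\cN_{j+1}\le\tfrac12\cN_j .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{scale} with initial time $t_j$ and $\Theta=\theta_j$, so that $g(0)=G(t_j)$. The function $z=g-M$ must solve
\[
(\partial_\tau+\cT)z=\cL z+Q(z,z)-\delta_jv_1v_2M .
\]
For small $\eta_1$, Lemma \ref{Lp} with \eqref{choice} gives a solution on $[0,\tau_*]$ with $[z]\le C(\cE_j+\delta_j)$. By \eqref{chi}, the function $h=z+\delta_j\chi$ solves
\[
(\partial_\tau+\cT)h=\cL h+Q(z,z)-\delta_j^2v_2\partial_{v_1}\chi,\qquad\|h(0)\|_4=\cE_j,\qquad\Pi\bar h(0)=0 .
\]
By \eqref{bil} and Lemma \ref{Lsplit}, the source has norm at most $C(\cE_j+\delta_j)^2$ in $L^1(0,\tau_*;X_4)$. In view of \eqref{freq}, Lemma \ref{Llin} applies to every Fourier mode. Hence
\begin{equation}\label{hest}
\sup_{[0,\tau_*]}\|h\|_4\le C(\cE_j+\delta_j^2),\qquad\|h(\tau_*)\|_4\le\tfrac18\cE_j+C(\cE_j+\delta_j)^2 .
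\end{equation}
The source in the equation for $z_{\ne}$ is $\big(Q(z_{\ne},z)+Q(\bar z,z_{\ne})\big)_{\ne}$, and its norm is at most $C[z][z_{\ne}]$. For small $\eta_1$ we obtain
\begin{equation}\label{zest}
[z_{\ne}]\le C\cN_j,\qquad\|z_{\ne}(\tau_*)\|_4\le\tfrac14\cN_j .
\end{equation}

It remains to return to the actual temperature. Put $\ell^2=\theta/\theta_j=\frac13\int|v|^2\bar g\dd v$. Then
\[
\frac{\dd\ell^2}{\dd\tau}=-\frac23\delta_j\int v_1v_2\bar z\dd v,
\]
which gives the last bound in \eqref{step1}. We have $G=\mathcal D_\ell g$, where $\mathcal D_\ell g(v)=\ell^3g(\ell v)$, and $\delta(t)=\ell^{-\gamma}\delta_j$. Therefore
\[
G-M+\delta(t)\chi=\mathcal D_\ell h+(\mathcal D_\ell M-M)-\delta_j(\mathcal D_\ell\chi-\chi)+(\ell^{-\gamma}-1)\delta_j\chi .
\]
For small $\eta_1$ the norm of $\mathcal D_\ell$ on $X_4$ is at most $2$. Since $\nabla\chi\in L^1_5$, the last three terms have norm at most $C|\ell-1|$. Thus
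\[
\cE\le2\|h\|_4+C\delta_j(\cE_j+\delta_j),\qquad\cN\le2\|z_{\ne}\|_4 .
\]
After decreasing $\eta_1$ once more, \eqref{step1} and \eqref{step2} follow from \eqref{hest} and \eqref{zest}.
\end{proof}

\subsubsection{Uniform-in-time estimates}

We prove by induction that the solution exists on $[t_0,t_j]$, that $\delta\le2\delta(t_0)$ there, and that
\begin{equation}\label{ind}
\cE_j\le2^{-j}\cE(t_0)+4C_1\delta_j^2,\qquad\cN_j\le2^{-j}\cN(t_0).
\end{equation}
Note that $\cE(t_0)+\cN(t_0)\le C\eta$. The case $j=0$ is trivial.

Assume that the statement holds up to the index $j$. If $a=0$, then $\kappa$ is constant. If $a>0$, then $\kappa$ is proportional to $\delta^{-(1-\gamma)/\gamma}$. In both cases $\kappa(t_j)\ge\kappa_1$. Also $\cE_j+\delta_j\le C\eta\le\eta_1$ if $\eta_0$ is small, so Lemma \ref{Lstep} applies.

By \eqref{step1}, for small $\eta_0$ we have $\frac34\delta_j^2\le\delta^2\le2\delta_j^2$ on $[t_j,t_{j+1}]$, and $\tau(t)$ increases by at most $2\tau_*$ on this interval. Now \eqref{step2} gives \eqref{ind} for $j+1$. Together with \eqref{step1}, this shows that the last two estimates in \eqref{crit} hold on $[t_0,t_{j+1}]$, with constants independent of $j$.

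It remains to show that the gas does not cool, which is only an issue for $a>0$. By \eqref{chi} we have $|P+\mu_0\delta|\le\cE$. Hence \eqref{y} gives
\begin{equation}\label{ode}
\Big|\frac{\dd}{\dd\tau}\frac1\delta-\frac{\gamma\mu_0}3\delta\Big|\le C\delta^2+C\eta e^{-c\tau}.
\end{equation}
Since $\delta\le3\eta$ on $[t_0,t_{j+1}]$, for small $\eta_0$ it follows that
\begin{equation}\label{ode2}
\frac{\dd}{\dd\tau}\frac1\delta\ge\frac{\gamma\mu_0}6\delta-C\eta e^{-c\tau}.
\end{equation}
So $1/\delta\ge1/\delta(t_0)-C\eta\ge1/(2\delta(t_0))$, because $\delta(t_0)\le\eta\le\eta_0$. This closes the induction.

By \eqref{temp}, $\theta$ grows at most exponentially in $t$. The times $t_j$ therefore cannot accumulate, and $t_j\to\infty$. The proof of Proposition \ref{P1} is complete. \qed

\subsection{Proof of Proposition \ref{P2}}

\subsubsection{Profiles with small entropy production}

The following lemma requires no upper bound on the entropy. This matters because we have no uniform bound for the entropy of $G[F]$ at this stage.

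\begin{lemma}\label{LD}
Let $G$ be normalized with $\|G\|_5\le C_0$. Then
\begin{equation}\label{sqrtD}
\iiint B\,|G'G_*'-GG_*|\br v^2\dd\sigma\dd v_*\dd v\le C\sqrt{D(G)} .
\end{equation}
If $G_n$ is a sequence of such functions with $D(G_n)\to0$, then $G_n\to M$ in $L^1_4$.
\end{lemma}

\begin{proof}
Since $(x-y)\log(x/y)\ge4(\sqrt x-\sqrt y)^2$, estimate \eqref{sqrtD} follows from the Cauchy--Schwarz inequality and the moment bound.

Let $0<r\le1$, and let $\mathcal B$ be a ball of radius $r$. For fixed $v$ and $v_*$, the set of $\sigma$ with $v'\in\mathcal B$ has measure at most $C\min\{1,r^2|v-v_*|^{-2}\}$. Hence $\int_{\mathcal B}Q^+(G,G)\dd v\le Cr^\gamma$. By \eqref{sqrtD} and Lemma \ref{Lk}(iii), $\int_{\mathcal B}G\dd v\le C(r^\gamma+\sqrt{D(G)})$. Consequently,
\begin{equation}\label{diag}
\iint_{|v-v_*|<r}GG_*\dd v_*\dd v\le C\big(r^\gamma+\sqrt{D(G)}\big).
\end{equation}

Let $Q_0$ be the gain operator with the constant kernel $1/4\pi$. It satisfies $\|Q_0(f,g)\|_{L^1}\le\|f\|_{L^1}\|g\|_{L^1}$. Let $G^r$ be $Q_0(G,G)$ with the integration restricted to $|v-v_*|\ge r$, where $B\ge b_0r^\gamma$. By \eqref{sqrtD} and \eqref{diag}, both $\|G-G^r\|_{L^1}$ and $\|G-Q_0(G,G)\|_{L^1}$ are at most $C(r^\gamma+r^{-\gamma}\sqrt{D(G)})$. Therefore
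\begin{equation}\label{approx}
\|G-Q_0(G^r,G^r)\|_{L^1}\le C\big(r^\gamma+r^{-\gamma}\sqrt{D(G)}\big).
\end{equation}

The function $G^r$ is an average of uniform measures on spheres of radius at least $r/2$. So its Fourier transform satisfies $|\widehat{G^r}(\zeta)|\le\min\{1,2/(r|\zeta|)\}$. Bobylev's identity \cite{Bo88} states that
\[
\widehat{Q_0(f,g)}(\zeta)=\frac1{4\pi}\int_{S^2}\hat f(\zeta^+)\hat g(\zeta^-)\dd\sigma,\qquad\zeta^\pm=\frac{\zeta\pm|\zeta|\sigma}2 .
\]
Here $|\zeta^+||\zeta^-|=\frac12|\zeta|^2\sin\vartheta$, where $\vartheta$ is the angle between $\zeta$ and $\sigma$. The Fourier transform of $Q_0(G^r,G^r)$ is thus bounded by $\min\{1,Cr^{-2}|\zeta|^{-2}\}$. For fixed $r$, these functions are bounded in $H^{1/4}(\R^3)$.

By Rellich's theorem and \eqref{approx}, with $r$ arbitrarily small, the sequence $G_n$ is precompact in $L^1_{\rm loc}$. By the moment bound it is precompact in $L^1_4$. Any limit $G$ is normalized, and Fatou's lemma gives $G'G_*'=GG_*$ almost everywhere. By the classical characterization of equilibria \cite[Chapter 3]{CIP}, $G=M$.
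\end{proof}

\subsubsection{Growth of the temperature}

Write $G=G[F]$ and $\tau(t)=\int_0^t\bar\rho\,\theta^{\gamma/2}\dd s$. In this subsection the constants may depend on $F_{\ini}$, $a$ and $\bar\rho$.

\textbf{Step 1}: Entropy and moments.

Maxwellians minimize $H$ at given mass and energy, so $H(F)\ge-C-\frac32\bar\rho\log\theta$. Also $D(F)=\bar\rho^2\theta^{\gamma/2}D(G)$. Hence \eqref{Hthm} gives
\begin{equation}\label{Dint}
\int_0^\tau D(G)\dd\tau'\le C+\tfrac32\log\theta .
\end{equation}
In particular $\inf\theta>0$. So $\delta$ is bounded and $\tau(t)\to\infty$. By \eqref{temp}, the profile solves
\begin{equation}\label{Geq}
\partial_\tau G=\delta v_2\partial_{v_1}G-\tfrac13\delta P\operatorname{div}_v(vG)+Q(G,G).
\end{equation}
Test this equation with $\br v^5$. Lemma \ref{Lk}(i) bounds $\int b\,(\br{v'}^5+\br{v_*'}^5)\dd\sigma$ by
\[
\varpi_0(\br v^5+\br{v_*}^5)+C\big(\br v^3\br{v_*}^2+\br v^2\br{v_*}^3\big).
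\]
We also have $|v-v_*|^\gamma\ge\br v^\gamma-\br{v_*}^\gamma$ and $\|G\|_2=4$. It follows that
\[
\frac{\dd}{\dd\tau}\|G\|_5\le-c\|G\|_{5+\gamma}+C\|G\|_5\le-c\|G\|_5^{1+\gamma/5}+C\|G\|_5 .
\]
Thus $\sup_t\|G\|_5<\infty$.

If $a=0$, then $\delta=0$ and $\theta$ is constant, and the proposition follows from \eqref{Dint} and Lemma \ref{LD}. From now on let $a>0$. By \eqref{y}, $1/\delta$ grows at most linearly in $\tau$. So $\log\theta\le C\log(2+\tau)$, and
\begin{equation}\label{Dlog}
\int_0^\tau D(G)\dd\tau'\le C\log(2+\tau).
\end{equation}

\textbf{Step 2}: The stress equation.

Testing \eqref{Geq} with $v_1v_2$ and using \eqref{sqrtD}, we find
\[
\Big|\frac{\dd P}{\dd\tau}+\delta J\Big|\le C\sqrt{D(G)},\qquad J:=\int v_2^2G\dd v-\tfrac23P^2 .
\]
The quantity $J$ is bounded, and $J=1$ when $G=M$. By Lemma \ref{LD} there is $d_0>0$ such that $J\ge\frac12$ whenever $D(G)\le d_0$. Since $\delta$ is bounded, we have $\frac12\delta\le\delta J+C\sqrt{D(G)}$ whether or not $D(G)\le d_0$. Therefore
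\[
\delta\le-2\frac{\dd P}{\dd\tau}+C\sqrt{D(G)} .
\]
Integrate this inequality, and use $|P|\le\frac32$ and \eqref{Dlog}. We obtain
\[
\int_0^\tau\big(\delta+D(G)\big)\dd\tau'\le C+C\sqrt{\tau\log(2+\tau)}=o(\tau).
\]
So $\delta+D(G)\to0$ along some sequence of times tending to infinity. Lemma \ref{LD} now completes the proof of Proposition \ref{P2}. \qed

\subsection{Proof of Theorem \ref{th1}}

By Proposition \ref{P2}, the Knudsen number of $F$ is bounded below by some $2\kappa_0>0$. Take $\eta_0$ and $C$ from Proposition \ref{P1}, and choose $\eta'\in(0,\eta_0]$ with $2C\eta'\le\varepsilon$. By Proposition \ref{P2} there is a time $t_1$ at which $F$ satisfies
\[
\|G[F](t_1)-M\|_4+\delta(t_1)\le\eta'/2 .
\]
On $[0,t_1]$ we look for $f=F+h$, where
\[
(\partial_t+\cT+\nu_F)h=K_Fh+Q(h,h),\qquad h(0)=f_{\ini}-F_{\ini}.
\]
For small $\eta$, Lemma \ref{Lp} with \eqref{choice} gives a solution with $\sup_{[0,t_1]}\|h\|_4\le C(F,t_1)\eta$. By Lemma \ref{Lu}, $f\ge0$.

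As $\eta\to0$, the temperature of $f$ converges to that of $F$, uniformly on $[0,t_1]$. Dilations are strongly continuous on $L^1_4$, and $F([0,t_1])$ is compact. Hence
\[
\sup_{[0,t_1]}\|G[f]-G[F]\|_4\to0 .
\]
For small $\eta$ this supremum is at most $\varepsilon$. Moreover, both $f$ and $F$ then satisfy the hypotheses of Proposition \ref{P1} at time $t_1$, with size at most $\eta'$. So $f$ is global, and for $t\ge t_1$ both profiles stay within $C\eta'\le\varepsilon/2$ of $M$. Uniqueness follows from Lemma \ref{Lu}. \qed

\subsection{Proof of Theorem \ref{th2}}

We use \eqref{scale} with $t_0=0$ and $\Theta=\bar\theta$. Then $g(0)=g_{\ini}$, and \eqref{thresh} reads $\kappa^{-1}+\delta\le\varepsilon_0$. Let $\eta_0$ be the constant of Proposition \ref{P1} for $\kappa_0=1$.

\textbf{Step 1}: The limiting dynamics.

Let $\bar u$ solve $\partial_\tau\bar u=Q(\bar u,\bar u)$ with datum $\bar g_{\ini}$. For $q\ne0$ put
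\[
u_q(\tau,v)=g_{\ini,q}(v)\exp\Big(-\int_0^\tau\nu_{\bar u}(s,v)\dd s\Big).
\]
Then $u=\bar u+u_{\ne}$ solves
\[
\partial_\tau u=\mathcal Q(u):=Q^+(\bar u,\bar u)-\nu_{\bar u}u,\qquad u(0)=g_{\ini}.
\]
By Proposition \ref{P2} with $a=0$ and Lemma \ref{Lk}(iii), we have $\nu_{\bar u}\ge c>0$. The same proposition allows us to fix $\tau_1\ge1$ such that
\begin{equation}\label{tau1}
\|u(\tau_1)-M\|_4\le\|\bar u(\tau_1)-M\|_4+e^{-c\tau_1}\|g_{\ini}\|_4\le\eta_0/2 .
\end{equation}
By Lemma \ref{Lgauss} there is $\lambda_1>0$ such that $u$ is bounded in the norm with weight $e^{4\lambda_1\br v^2}$. We assume $\delta\tau_1\le\frac14$ and put
\[
\omega=\exp\Big(\lambda_1\Big(1-\frac\tau{2\tau_1}\Big)\br v^2\Big),\qquad d=\frac{\lambda_1}{4\tau_1}\br v^2 .
\]
Gaussian weights that decrease in time are a classical device for absorbing the growth of the collision frequency. On $[0,\tau_1]$ we have $(\partial_\tau-\delta v_2\partial_{v_1})\log\omega\le-d$. Also $\|\br vUu\|_\omega\le C$, uniformly in $\kappa$ and $\delta$.

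\textbf{Step 2}: The residual.

Put $r=Q(Uu,Uu)-U\mathcal Q(u)$. We claim that
\begin{equation}\label{resid}
\int_0^{\tau_1}\|r\|_\omega\dd\tau\to0\qquad\text{as }\kappa^{-1}+\delta\to0 .
\end{equation}
The integrand is bounded, so it suffices to consider a fixed $\tau>0$. In \eqref{free}, the factor $e^{-i\tau\xi\cdot v}$ is an isometry. The shear converges strongly to the identity as $\delta\to0$, and $u$ has Gaussian weight to spare. By \eqref{bil} we may therefore set $\delta=0$, with an error that is $o(1)$ uniformly in $\kappa$.

With $s=\kappa\tau$ and $u_q^s=e^{-isq\cdot v}u_q$, we then have
\[
r=\sum_{(p,q)\ne(0,0)}e^{i(p+q)\cdot x}\,Q^+(u_p^s,u_q^s)-\sum_p\sum_{q\ne0}e^{i(p+q)\cdot x}\,\nu_{u_q^s}\,u_p^s .
\]
Each term is bounded pointwise by the same expression with $|u_p|$ and $|u_q|$ in place of $u_p^s$ and $u_q^s$. The norms of these bounds are summable. By dominated convergence, it is enough to show that each term tends to $0$ for almost every $v$ as $s\to\infty$.

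For $\nu_{u_q^s}(v)$ this is the Riemann--Lebesgue lemma. In the gain term, write $v_*=v+\varrho n$ with $\varrho>0$ and $n\in S^2$. The phase is
\[
p\cdot v'+q\cdot v_*'=(p+q)\cdot v+\frac\varrho2\big[(p+q)\cdot n+(p-q)\cdot\sigma\big].
\]
Since $(p,q)\ne(0,0)$, the bracket is nonzero for almost every $(n,\sigma)$. For almost every $v$ the amplitude $B\,u_p(v')u_q(v_*')$ is integrable in $(v_*,\sigma)$. We apply the Riemann--Lebesgue lemma in $\varrho$, and then dominated convergence in $(n,\sigma)$. This proves \eqref{resid}.

\textbf{Step 3}: Application of the criterion.

We look for $g=Uu+h$, where
\[
(\partial_\tau+\cT)h=\mathcal Kh+Q(h,h)+r,\qquad\mathcal Kh=Q(Uu,h)+Q(h,Uu),\qquad h(0)=0 .
\]
By \eqref{bil},
\[
\|\mathcal Kh\|_\omega\le C\|\br vh\|_\omega\le\tfrac12\|dh\|_\omega+C\|h\|_\omega .
\]
So Lemma \ref{Lp} applies with $\nu_1=0$, and its constants do not depend on $\kappa$ or $\delta$. By \eqref{resid}, the solution $h$ exists on $[0,\tau_1]$ when $\kappa^{-1}+\delta$ is small, and $[h]\to0$. The Gaussian bound and the equation make $g$ continuous in time with values in $X_4$. By Lemma \ref{Lu}, $g\ge0$.

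Since $\bar u(\tau_1)$ is a fixed function, \eqref{tau1} gives $\|g(\tau_1)-M\|_4\le\eta_0/2+o(1)$. By \eqref{temp}, the temperature changes by a factor $1+O(\delta\tau_1)$ on this interval. Hence, if $\varepsilon_0$ is small, Proposition \ref{P1} with $\kappa_0=1$ applies at the time corresponding to $\tau_1$. The solution is therefore global. Uniqueness follows from Lemma \ref{Lu}. \qed

\section{Asymptotic behavior of the solution}\label{s4}

We now prove Theorem \ref{th3}. Each solution under consideration satisfies the hypotheses of Proposition \ref{P1} at some time $t_0$. Thus \eqref{crit} holds for $t\ge t_0$, and so do \eqref{ode} and \eqref{ode2} if $a>0$. In this section the constants may depend on the solution.

If $a=0$, then $\theta$ is constant, $\delta=0$ and $\tau=\bar\rho\,\theta^{\gamma/2}(t-t_0)$. The assertion is then contained in \eqref{crit}. From now on let $a>0$.

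\subsection{Growth rate of the temperature}

Put $y=1/\delta=\bar\rho\,\theta^{\gamma/2}/a$, so that $\tau'(t)=ay$. In the original time variable, \eqref{ode2} reads
\[
y'(t)\ge\frac{\gamma\mu_0a}6-Ce^{-c\tau}\tau'(t).
\]
The last term has a finite integral over $[t_0,\infty)$, and $y$ is bounded below by a positive constant. Hence
\begin{equation}\label{lower}
y(t)\ge c\,(1+t),\qquad\tau(t)\ge ct^2-C .
\end{equation}
Similarly, \eqref{ode} reads
\[
\Big|y'(t)-\frac{\gamma\mu_0a}3\Big|\le\frac Cy+Ce^{-c\tau}\tau'(t).
\]
Integrating and using \eqref{lower}, we get $y(t)=\frac13\gamma\mu_0a\,t+O(\log t)$. This is \eqref{as1}.

\subsection{Decay rates of the profile and of the spatial variations}

By \eqref{crit} and \eqref{lower},
\[
\cE(t)\le Ce^{-ct^2}+C(1+t)^{-2},\qquad\cN(t)\le Ce^{-ct^2}.
\]
The first estimate is \eqref{as2}. For the second, note that $\|f_{\ne}\|_4\le\bar\rho\max\{1,\theta^2\}\,\cN$ and that $\theta$ grows polynomially by \eqref{as1}. This gives \eqref{as3} with a smaller $c$, and completes the proof of Theorem \ref{th3}. \qed

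\begin{thebibliography}{99}

\bibitem{Ab} F. Abrahamsson, Strong $L^1$ convergence to equilibrium without entropy conditions for the Boltzmann equation, \emph{Comm. Partial Differential Equations} 24 (1999), 1501--1535.

\bibitem{ACGM} R. Alonso, J. A. Ca\~nizo, I. Gamba, C. Mouhot, A new approach to the creation and propagation of exponential moments in the Boltzmann equation, \emph{Comm. Partial Differential Equations} 38 (2013), 155--169.

\bibitem{Ar} L. Arkeryd, On the Boltzmann equation, I and II, \emph{Arch. Rational Mech. Anal.} 45 (1972), 1--34.

\bibitem{AEP} L. Arkeryd, R. Esposito, M. Pulvirenti, The Boltzmann equation for weakly inhomogeneous data, \emph{Comm. Math. Phys.} 111 (1987), 393--407.

\bibitem{Bo88} A. V. Bobylev, The theory of the nonlinear spatially uniform Boltzmann equation for Maxwell molecules, \emph{Soviet Sci. Rev. Sect. C} 7 (1988), 111--233.

\bibitem{Bo} A. V. Bobylev, Moment inequalities for the Boltzmann equation and applications to spatially homogeneous problems, \emph{J. Stat. Phys.} 88 (1997), 1183--1214.

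\bibitem{BNV} A. V. Bobylev, A. Nota, J. J. L. Vel\'azquez, Self-similar asymptotics for a modified Maxwell--Boltzmann equation in systems subject to deformations, \emph{Comm. Math. Phys.} 380 (2020), 409--448.

\bibitem{CGN} F.-U. Caja-Lopez, M. P. Gualdani, A. Nota, The Landau equation: well-posedness and singularities of homoenergetic solutions, arXiv:2611.05236.

\bibitem{Ce} C. Cercignani, Existence of homoenergetic affine flows for the Boltzmann equation, \emph{Arch. Rational Mech. Anal.} 105 (1989), 377--387.

\bibitem{CIP} C. Cercignani, R. Illner, M. Pulvirenti, \emph{The Mathematical Theory of Dilute Gases}, Springer, 1994.

\bibitem{DB} G. Di Blasio, Differentiability of spatially homogeneous solutions of the Boltzmann equation in the non Maxwellian case, \emph{Comm. Math. Phys.} 38 (1974), 331--340.

\bibitem{DiL} R. J. DiPerna, P.-L. Lions, On the Cauchy problem for Boltzmann equations: global existence and weak stability, \emph{Ann. of Math.} 130 (1989), 321--366.

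\bibitem{DHWY} R. Duan, F. Huang, Y. Wang, T. Yang, Global well-posedness of the Boltzmann equation with large amplitude initial data, \emph{Arch. Ration. Mech. Anal.} 225 (2017), 375--424.

\bibitem{DL1} R. Duan, S. Liu, The Boltzmann equation for uniform shear flow, \emph{Arch. Ration. Mech. Anal.} 242 (2021), 1947--2002.

\bibitem{DL2} R. Duan, S. Liu, Uniform shear flow via the Boltzmann equation with hard potentials, arXiv preprint.

\bibitem{DLSS} R. Duan, S. Liu, S. Sakamoto, R. M. Strain, Global mild solutions of the Landau and non-cutoff Boltzmann equations, \emph{Comm. Pure Appl. Math.} 74 (2021), 932--1020.

\bibitem{DLS} R. Duan, S. Liu, S. Shen, Global stability of the inhomogeneous sheared Boltzmann equation in torus, arXiv:2509.13921.

\bibitem{Ga} V. S. Galkin, On a class of solutions of Grad's moment equations, \emph{J. Appl. Math. Mech.} 22 (1958), 532--536.

\bibitem{GS} V. Garz\'o, A. Santos, \emph{Kinetic Theory of Gases in Shear Flows: Nonlinear Transport}, Kluwer, 2003.

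\bibitem{Gl} R. T. Glassey, \emph{The Cauchy Problem in Kinetic Theory}, SIAM, 1996.

\bibitem{GMM} M. P. Gualdani, S. Mischler, C. Mouhot, Factorization of non-symmetric operators and exponential $H$-theorem, \emph{M\'em. Soc. Math. Fr.} 153 (2017).

\bibitem{IS} R. Illner, M. Shinbrot, The Boltzmann equation: global existence for a rare gas in an infinite vacuum, \emph{Comm. Math. Phys.} 95 (1984), 217--226.

\bibitem{JNV1} R. D. James, A. Nota, J. J. L. Vel\'azquez, Self-similar profiles for homoenergetic solutions of the Boltzmann equation: particle velocity distribution and entropy, \emph{Arch. Ration. Mech. Anal.} 231 (2019), 787--843.

\bibitem{JNV2} R. D. James, A. Nota, J. J. L. Vel\'azquez, Long-time asymptotics for homoenergetic solutions of the Boltzmann equation: collision-dominated case, \emph{J. Nonlinear Sci.} 29 (2019), 1943--1973.

\bibitem{Ka} S. Kawashima, The Boltzmann equation and thirteen moments, \emph{Japan J. Appl. Math.} 7 (1990), 301--320.

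\bibitem{Ke} B. Kepka, Longtime behavior of homoenergetic solutions in the collision dominated regime for hard potentials, \emph{Pure Appl. Anal.} 6 (2024).

\bibitem{LE} A. W. Lees, S. F. Edwards, The computer study of transport processes under extreme conditions, \emph{J. Phys. C} 5 (1972), 1921--1929.

\bibitem{LLS} Y. Li, P. Lu, Z. Shang, Global well-posedness and asymptotic behavior of large strong solutions to the 3D full compressible Navier--Stokes equations with temperature-dependent coefficients, arXiv preprint, August 2025.

\bibitem{Mo} C. Mouhot, Rate of convergence to equilibrium for the spatially homogeneous Boltzmann equation with hard potentials, \emph{Comm. Math. Phys.} 261 (2006), 629--672.

\bibitem{Tr} C. Truesdell, On the pressures and the flux of energy in a gas according to Maxwell's kinetic theory, II, \emph{J. Rational Mech. Anal.} 5 (1956), 55--128.

\bibitem{Uk} S. Ukai, On the existence of global solutions of mixed problem for non-linear Boltzmann equation, \emph{Proc. Japan Acad.} 50 (1974), 179--184.

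\end{thebibliography}

\end{document}
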